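# Bounded chromatic height detects p-fusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ there is an integer $n(p)$ such that, in all finite groups, conjugacy of commuting $n(p)$-tuples of $p$-elements detects control of $p$-fusion. Consequently a map between $p$-completed classifying spaces of finite groups is a homotopy equivalence as soon as it is a $K(n(p))$-equivalence. Benson, Grodal and Henke needed height at least the $p$-rank of the target, and suggested that this might be close to optimal. On the way we prove that every finite group has an abelian $p$-subgroup of bounded rank whose centralizer is $p$-nilpotent.

## Introduction

Fix a prime $p$. Mislin [Mi] proved that a homomorphism $H\to G$ of finite groups is a mod $p$ cohomology isomorphism if and only if it induces an isomorphism of $p$-fusion systems. Benson, Grodal and Henke [BGH, Theorems C and D] showed that it suffices to have an isomorphism in Morava $E$-theory with $p$ inverted, at some height $n\ge \mathrm{rk}_p(G)$. Equivalently, it suffices to have a bijection on conjugacy classes of commuting $n$-tuples of $p$-elements. They showed that height $1$ is not enough, and speculated that their bound "may be close to optimal".

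Later refinements restrict the abelian subgroups to be tested to those inside the hyperfocal subgroup [HL], or to those of rank at least two [WXZ]. They do not bound the rank from above. To our knowledge, bounds independent of $G$ were known only in special cases. Cyclic subgroups suffice when $H$ is a Sylow subgroup or its normalizer (see [HL, Theorem B]). Pairs suffice when $H$ contains an abelian Sylow subgroup of $G$, by the base size theorem of Halasi and Podoski [HP].

We show that one height works for all finite groups. Write $\mathrm{Rep}(\mathbb Z_p^n,\mathcal F)$ for the set of $\mathcal F$-classes of commuting $n$-tuples in the underlying $p$-group of a fusion system $\mathcal F$.

**Theorem A.** *There is an integer $n(p)$ with the following property. Let $G$ be a finite group with Sylow $p$-subgroup $S$, let $\mathcal E$ be a saturated fusion system on a finite $p$-group $T$, and let $\varphi:T\to S$ be a fusion preserving homomorphism. Suppose that for some $n\ge n(p)$ the map*
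$$\mathrm{Rep}(\mathbb Z_p^n,\mathcal E)\to \mathrm{Rep}(\mathbb Z_p^n,\mathcal F_S(G))$$
*is bijective. Then $\varphi$ is an isomorphism $T\cong S$ carrying $\mathcal E$ onto $\mathcal F_S(G)$.*

In particular, suppose that a homomorphism $H\to G$ is bijective on classes of commuting $n(p)$-tuples of $p$-elements. Then its kernel has order prime to $p$, and its image has index prime to $p$ and controls $p$-fusion.

**Theorem B.** *Let $n\ge n(p)$, let $H$ and $G$ be finite groups, and let $f:BH^\wedge_p\to BG^\wedge_p$ be any map. The following are equivalent.*

1. *$f$ is a homotopy equivalence.*
2. *$f$ is a $K(n)$-equivalence.*
3. *$f$ induces an isomorphism on $E_n^*(-)[1/p]$, where $E_n$ is Morava $E$-theory.*

By comparison, Bousfield's $K(n)$-Whitehead theorem for general spaces [Bo] gives a mod $p$ cohomology isomorphism only in degrees at most $n$.

**Theorem C.** *There is an integer $a(p)$ such that every finite group has an abelian $p$-subgroup of rank at most $a(p)$ whose centralizer is $p$-nilpotent.*

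Section 2 finds $p$-elements with small centralizers in simple groups, and Section 3 proves Theorem C. Section 4 treats groups with a self-centralizing normal $p$-subgroup. Section 5 reduces Theorem A to that case, by showing that a failure of control of fusion persists in suitable centralizers.

The proofs use the classification of finite simple groups. We do not determine the least value of $n(p)$.

## 1. Conventions and quoted results

Groups are finite unless stated otherwise. *Bounded* means bounded in terms of $p$ and of the bounds assumed in the statement at hand. A *tuple* always means a commuting tuple of $p$-elements.

A group $G$ has *characteristic $p$* if $C_G(O_p(G))\le O_p(G)$. This property passes to normal subgroups, to subgroups containing $O_p(G)$, and to centralizers of $p$-subgroups. It implies that $O_{p'}(G)=1$, and that $G/O_p(G)$ acts faithfully on the Frattini quotient of $O_p(G)$.

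A $p$-subgroup $R\le G$ is *radical* if $R=O_p(N_G(R))$. Such an $R$ contains every $p$-subgroup $D$ normalized by $N_G(R)$, since $N_{DR}(R)$ is a normal $p$-subgroup of $N_G(R)$.

For $d\ge5$, the groups with no section $\mathrm{Alt}_d$ form a class closed under sections and extensions. We call a group *restricted* if it lies in this class for a bounded $d$. All $p$-solvable groups are restricted. So are subgroups of $GL_m(F)$ for bounded $m$, since their Sylow $r$-subgroups are abelian for primes $r>m$ different from $\mathrm{char}\,F$.

We use the following consequences of the classification.

* **(C1)** If $L$ is nonabelian simple, then $\mathrm{Out}(L)$ is solvable of derived length at most $3$. If $L$ is also restricted, then it has bounded order or is of Lie type of bounded rank. In particular it has a faithful linear representation of bounded degree. See [GLS3].
* **(C2)** A restricted primitive permutation group of degree $m$ has order at most $m^b$, with $b$ bounded [BCP].
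* **(C3)** Suppose $W$ has a strongly $p$-embedded subgroup. Then either its Sylow $p$-subgroups are cyclic or generalized quaternion, or $O^{p'}(W/O_{p'}(W))$ is almost simple. In the latter case the socle is of Lie rank one in characteristic $p$, is $\mathrm{Alt}_{2p}$, or belongs to a finite list [GLS3, §7.6].
* **(C4)** Let $L_{p'}(G)$ be the subgroup generated by the $p$-elements in the preimage of the layer $E(G/O_{p'}(G))$. Then $L_{p'}(C_G(x))\le L_{p'}(G)$ for every $p$-element $x$ [GLS2, §5].

Call a group *thin* if it is a $p'$-group or has a strongly $p$-embedded subgroup. By (C3), thin groups are restricted. The following facts are elementary: a thin group has no nontrivial normal $p$-subgroup, its subnormal subgroups are thin, and a direct product of two groups of order divisible by $p$ is not thin.

## 2. Simple groups

**Proposition 2.1.** *Let $L$ be nonabelian simple. Every coset of $L$ in $\mathrm{Aut}(L)$ having $p$-power order in $\mathrm{Out}(L)$ contains a $p$-element $x$ with $C_L(x)$ restricted.*

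**Proposition 2.2.** *Let $L$ be nonabelian simple, and let $Q\le L$ be a $p$-subgroup with $N_L(Q)/Q$ thin. Then $Q$ contains an element $y$ with $C_L(y)$ restricted.*

In both proofs we may assume that $L$ is alternating of large degree or classical of large dimension, since otherwise $L$ itself is restricted.

A permutation with boundedly many cycles of each length has restricted centralizer, and so does its square. The base $p$ expansion of $m$ gives such a $p$-element in $\mathrm{Sym}_m$.

For classical groups we use the standard facts in [KL, Chapter 2]. Let $V$ be the natural module, over the field $\mathbb F$. Let $I=I(V)$ be the full isometry group and put $K=[I,I]$, so that $L=K/Z(K)$. In the linear case $I=GL(V)$, and "orthogonal decomposition" means direct sum decomposition. The group $I/K$ is abelian and $2$-generated. Every element of $I$ of determinant $\pm1$ has its square in $K$.

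Let $\mu(g)$ be the largest dimension of an eigenspace of $g$ over $\overline{\mathbb F}$. We need four facts.

* **(M1)** We have $\mu(g\oplus h)\le\mu(g)+\mu(h)$, $\ \mu(g)\le\mu(g^k)\le k\mu(g)$, and $\mu(gh)\le\mu(g)+\mathrm{rank}(h-1)$.
* **(M2)** If $g$ cyclically permutes the summands of $V_1\oplus\dots\oplus V_k$, then $\mu(g)=\mu(g^k|_{V_1})$. Indeed, an eigenvector is determined by its eigenvalue and its first component.
* **(M3)** If $\mu(g)$ is bounded, then the centralizer of $g$ in $PGL(V)$ is restricted. Indeed, $C_{GL(V)}(g)$ is a unipotent group extended by a product of general linear groups of degrees at most $\mu(g)$, and passing to $PGL(V)$ adds only a cyclic quotient.
* **(M4)** For every $m$ there is a $p$-element $h\in SL_m$, defined over the prime field, with $\mu(h)<p$.

For (M4), take a Jordan block in characteristic $p$. Otherwise take fewer than $p$ copies of the companion matrix of each cyclotomic polynomial $\Phi_{p^i}$ ($i\ge1$), together with an identity block of size less than $p-1$. If $p=2$, replace the block $(-1)$ by $(1)$.

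If $\dim V\ge4$, write $V=\langle e_1,\dots,e_m\rangle\oplus\langle f_1,\dots,f_m\rangle\oplus V_0$ with $\dim V_0\in\{4,5\}$. When there is a form, the $(e_i,f_i)$ are orthogonal hyperbolic pairs and $V_0$ is their orthogonal complement. Define
$$j:SL_m(\mathbb F)\to I,\qquad j(g)=\mathrm{diag}(g,\bar g^{-T},1),$$
where the bar is trivial except in the unitary case. The element $j(h)$ shows that, in any dimension, a Sylow $p$-subgroup of $I(V)$ contains an element of determinant $1$ with bounded $\mu$.

### Proof of Proposition 2.1

For alternating groups use the permutation above. If $p=2$, reserve two points to adjust its parity.

Let $L$ be classical. The coset is represented by a semisimilarity $s$ or, in the linear case, possibly by $s\iota$. Here $\iota$ is inverse transpose followed by interchanging each $e_i$ with $f_i$. Note that $\iota$ centralizes the image of $j$.

The field automorphism $\sigma$ attached to $s$ has $p$-power order $f$. Replacing the coset by a power prime to $p$ does not affect the conclusion. So we may assume that $\sigma$ is the Frobenius map over its fixed field.

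By Witt's lemma and the equality $I=K\,I(V_0)$, we can multiply $s$ by an element of $K$ so that it fixes each $e_i$, multiplies the $f_i$ by a common scalar, and preserves $V_0$. The coset therefore contains an element $a$ with $a\,j(g)\,a^{-1}=j(\sigma(g))$ for all $g$.

Take $h$ as in (M4). By Lang's theorem there is $t\in SL_m(\overline{\mathbb F})$ with $\sigma^f(t)=th^{-1}$. Then $g=t\,\sigma(t)^{-1}$ lies in $SL_m(\mathbb F)$, and
$$u:=g\,\sigma(g)\cdots\sigma^{f-1}(g)=tht^{-1}.$$
Let $x$ be the $p$-part of $j(g)a$. It lies in the given coset, and $(j(g)a)^{2f}=j(u^2)a^{2f}$.

The automorphism $a^{2f}$ is induced by a linear map $b$ centralizing the perfect group $j(SL_m(\mathbb F))$. So $b$ preserves $V_0$ and is scalar on each of $\langle e_i\rangle$ and $\langle f_i\rangle$. The same holds for its $p$-part $b_p$. Now $x^{2f}$ is induced by $j(u^2)b_p$, which has $\mu\le4p+5$. Apply (M3). ∎

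### Proof of Proposition 2.2

Suppose first that $L$ is classical. Replace $Q$ by the Sylow $p$-subgroup of its preimage in $K$. Then $W=N_K(Q)/Q$ is thin, so $Q$ is radical in $K$. We seek $y\in Q$ with $\mu(y)$ bounded.

Suppose $\mathrm{char}\,\mathbb F=p$. By the Borel–Tits theorem, $Q$ is the unipotent radical of a parabolic subgroup. Its Levi factor is thin, so it has semisimple rank at most one: otherwise it would be generated by its proper parabolic subgroups over a Borel subgroup. Hence a Sylow $p$-subgroup of $K$ has the form $QX$, with $X$ trivial or a root subgroup. Write a conjugate of $j(h)$ as $yt$ with $y\in Q$ and $t\in X$. Since $\mathrm{rank}(t-1)$ is bounded, so is $\mu(y)$.

Now suppose $\mathrm{char}\,\mathbb F\ne p$. Steps 1–3 follow the Alperin–Fong analysis of radical subgroups [AF].

Put $N=N_I(Q)$ and $R=O_p(N)$. Then $R\cap K=Q$, so $N=N_I(R)$ and $R$ is radical in $I$. The group $N/R$ has $W$ as a normal subgroup, with $2$-generated abelian quotient. Hence $N$ is restricted, and

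> $(*)$ no subnormal subgroup of $N/R$ is a direct product of six groups of order divisible by $p$.

Indeed, a product of three such groups contains $C_p^3$, so it meets $W$ in a group of order divisible by $p$. Two such intersections would contradict thinness.

*Step 1: wreath decomposition.* Choose an orthogonal decomposition $V=\bigoplus_{i\in J}V_i$ into nonzero subspaces permuted by $N$, with $|J|$ maximal. Let $R_i\trianglelefteq N_i$ be the groups induced on $V_i$ by its stabilizers in $R$ and $N$. By maximality, $N_i$ preserves no proper orthogonal decomposition of $V_i$.

For an $R$-invariant subset $O\subseteq J$, let $R_O$ be the group induced by $R$ on $V_O=\bigoplus_{i\in O}V_i$. Since $R$ is radical, it contains $\prod_iR_i$, and it equals the product of the $R_O$ over the $R$-orbits $O$. So for an orbit $O$ and $i\in O$ we have $R_O=R_i\wr T_O$, with $T_O\le\mathrm{Sym}(O)$ transitive.

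The normalizer of $R_O$ in $I(V_O)$ lies in $N$, so it permutes the summands. Therefore
$$N_{I(V_O)}(R_O)/R_O\ \cong\ N_{I(V_i)}(R_i)/R_i\ \times\ N_{\mathrm{Sym}(O)}(T_O)/T_O .$$
The product of these groups over all orbits $O$ is normal in $N/R$. In particular $T_O$ is radical in $\mathrm{Sym}(O)$, and $N_{I(V_i)}(R_i)$ is restricted.

By [AF, §2], a transitive radical subgroup of a symmetric group is an iterated wreath product of regular elementary abelian groups, say of ranks $c_1,\dots,c_t$. Its normalizer quotient is $\prod_k GL_{c_k}(p)$. For $T_O$, the $c_k$ are bounded because $N$ is restricted, and at most five exceed $1$ by $(*)$. Induction on $t$ gives an element of $T_O$ with exactly $p^{\sum(c_k-1)}$ cycles.

Taking its $p$-th power if necessary, we obtain $\pi_O\in T_O$ with boundedly many cycles, and with at least two cycles if $|O|>1$.

*Step 2: outside boundedly many orbits, $R$ is a Sylow subgroup.* We have $N=\prod_\Theta N_{I(V_\Theta)}(R_\Theta)$, where $\Theta$ runs over the $N$-orbits on $J$. By $(*)$, at most five of the quotients $N_{I(V_\Theta)}(R_\Theta)/R_\Theta$ have order divisible by $p$. Call the $R$-orbits inside these $\Theta$ *exceptional*.

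If $\Theta$ consists of $u$ orbits of $R$, then $\mathrm{Sym}_u$ embeds in $N$. So there are boundedly many exceptional orbits. Let $V'$ be the sum of the remaining $V_\Theta$. The group $R'$ induced on $V'$ has $p'$-index in its normalizer, so it is a Sylow $p$-subgroup of $I(V')$.

*Step 3: each $R_i$ has a cyclic subgroup $Y_i$ of bounded index.* Let $A$ be a characteristic abelian subgroup of $R_i$. Its homogeneous components on $V_i$, grouped into dual pairs where necessary, form an $N_i$-invariant orthogonal decomposition. So there is only one component or one dual pair, and $A$ is cyclic. Also, if $R_i\ne1$, a central element $z$ of order $p$ has no nonzero fixed vector.

By P. Hall's theorem [Go, 5.4.9], $R_i$ is a central product of an extraspecial or trivial group $E$ with a group having a cyclic subgroup of index at most $2$. It remains to bound $|E|$.

Suppose $|E|=p^{2k+3}$ with $k\geq 1$. Then $E$ contains elements $a_1,b_1,\dots,a_k,b_k$ of order $p$, with $[a_l,b_l]=z$ and all other pairs commuting. The group $R_i$ is generated by these elements and their common centralizer $C$.

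Let $U$ be the common fixed space of the $a_l$. Then $V_i$ is the orthogonal sum of the spaces $b^vU$ for $v\in\mathbb F_p^k$, where $b^v=\prod b_l^{v_l}$. For $\tau\in\mathrm{Sym}_k$, the isometry $b^vu\mapsto b^{\tau v}u$ centralizes $C$ and permutes the $a_l$ and the $b_l$. Thus $\mathrm{Sym}_k\le N_{I(V_i)}(R_i)$, so $k$ is bounded.

We choose the $Y_i$ to be equal under the wreath product identifications within each orbit.

*Step 4: a criterion for bounded $\mu$.* Let $D\le I(V_i)$ be a $p$-group with restricted centralizer in $I(V_i)$, and let $\langle w\rangle$ have bounded index in $D$. We claim that $\mu(w)$ is bounded.

The centralizer of $D$ is a product of classical groups, whose dimensions are the multiplicities of the irreducible $D$-modules in $V_i$. These multiplicities are therefore bounded. By Frobenius reciprocity, $\mu(w)$ is at most $|D:\langle w\rangle|$ times the largest of them. This proves the claim. In particular, generators of $Y_i$ have bounded $\mu$.

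*Step 5: constructing the element.* Choose $x'\in R'$ of determinant $1$ with bounded $\mu$. Let $\pi$ be the product of the $\pi_O$ over the exceptional orbits, so that $\det\pi=\pm1$. Let $J_0$ contain one point of each cycle of each such $\pi_O$. Then $|J_0|$ is bounded.

In the symplectic and orthogonal cases, let $b\in\prod_{i\in J_0}Y_i$ have a generator in every coordinate. By (M1) and (M2), the element $y=(x'\pi b)^2\in R\cap K=Q$ has bounded $\mu$.

In the linear and unitary cases we must also arrange $\det b=1$. The Sylow subgroup $R'$ contains a cyclic subgroup $Y'$ with $\det Y'=\det R'$, all of whose elements $t$ satisfy $\mathrm{rank}(t-1)\le1$. Let $Y$ be the determinant one subgroup of $Y'\times\prod_{i\in J_0}Y_i$, and let $Z_i$ be its projection to $Y_i$. We claim that generators of $Z_i$ have bounded $\mu$.

If the $R$-orbit of $i$ has more than one point, it contains a second point of $J_0$. Then $Z_i=Y_i$ and the claim holds.

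Otherwise let $Q_i$ be the group induced by $Q$ on $V_i$. Its centralizer in $I(V_i)$ lies in $N$, so it is restricted. Choose a bounded even $e$ such that, for every $l$, all $e$-th powers in $R_l$ lie in $Y_l$. For $g\in Q$, the determinant of $g^e$ on an exceptional $V_O$ lies in $\det Y_l$ for $l\in O$, and its determinant on $V'$ lies in $\det Y'$. Since $\det g=1$, it follows that $g^e|_{V_i}\in Z_i$. So $Z_i$ contains a cyclic subgroup of bounded index in $Q_i$, and Step 4 proves the claim.

Choose a bounded $s$ with $p^s>|J_0|$. For each $i\in J_0$, consider the elements of $Y$ whose $i$-component generates a subgroup of index at least $p^s$ in $Z_i$. They form either the empty set or a subgroup of index $p^s$. So some $b\in Y$ avoids all these sets. Each of its components in the $Y_i$ has bounded $\mu$ by (M1), and again $y=(x'\pi b)^2$ works.

Finally let $L=\mathrm{Alt}_m$. Steps 1 and 2 apply with $I=\mathrm{Sym}_m$ and $K=L$, the $V_i$ being points and $I(V_O)$ meaning $\mathrm{Sym}(O)$. They give $x'\pi\in R$ with boundedly many cycles of each length. Take its square. ∎

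## 3. Proof of Theorem C

We make the centralizer first restricted, then $p$-solvable, then $p$-nilpotent. At each stage we choose a tuple of bounded length in the current centralizer.

**Lemma 3.1.** *Every group $G$ contains*

*(a) a $p$-element with restricted centralizer;*

*(b) a $p$-element whose image in every non-$p$-solvable quotient of $G$ is noncentral.*

*Proof.* Let $N$ be a minimal normal subgroup. We use induction on $|G|$.

(a) Choose a $p$-element $x$ with $C_{G/N}(xN)$ restricted. By closure under extensions, it suffices to find a $p$-element $x'\in xN$ with $C_N(x')$ restricted, with the bound of Proposition 2.1. This is clear if $N$ is abelian.

Otherwise consider an orbit of $\langle x\rangle$ on the simple factors of $N$, of length $t$ and containing $L$. Replacing $x$ by $lx$ with $l\in L$ multiplies the automorphism induced by $x^t$ on $L$ by $l$. So we can make this automorphism one supplied by Proposition 2.1. Do this for each orbit, obtaining $x'$.

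The element $x'$ has $p$-power order both modulo $N$ and in its action on $N$, so it is a $p$-element. Moreover $C_N(x')$ is isomorphic to the product of the groups $C_L(x'^t)$, one for each orbit.

(b) We find a $p$-element acting nontrivially on every non-$p$-solvable factor of a chief series, which suffices by Jordan–Hölder. Lift such an element from $G/N$. If $N$ is not $p$-solvable and the lift centralizes $N$, multiply it by a nontrivial $p$-element of $N$. ∎

The next lemma is of a familiar type. For solvable groups, part (b) is due to Babai [Ba], with a sharp bound by Sabatini [Sa].

**Lemma 3.2.** *Let $\Pi$ be a restricted permutation group on a set $J$.*

*(a) Some colouring of $J$ with a bounded number $c$ of colours has trivial stabilizer.*

*(b) Some subset of $J$ has a stabilizer all of whose orbits on $J$ have bounded length.*

*Proof.* We may assume that $\Pi$ is transitive.

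Suppose first that $\Pi$ is primitive of degree $m$. The normal closure of an element $g\neq1$ is transitive, and is generated by at most $\log_2|\Pi|$ conjugates of $g$. By (C2), $g$ moves at least $m/(b\log_2m)$ points. So at most $m^b\,2^{m-m/(2b\log_2m)}$ subsets have nontrivial stabilizer. Hence the number of regular orbits on subsets tends to infinity with $m$.

(a) Choose $c\ge3$ so that restricted primitive groups of degree at least $c$ have a regular orbit on subsets. We show by induction that a transitive group has at least $c$ regular orbits on colourings with $c$ colours.

In degree $m<c$, use injective colourings with different sets of colours. For a primitive group of larger degree, colour a regular subset and its complement, using different pairs of colours. For an imprimitive group, use $c$ regular orbits on the colourings of one block as colours for the action on blocks.

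(b) Choose $m_0\ge c$ so that restricted primitive groups of degree at least $m_0$ have $c$ regular orbits on subsets. We may assume $|J|\ge m_0$. In a maximal chain of blocks starting from a point, let $B$ be the first block of size at least $m_0$, and let $B'$ be its predecessor.

There are $c$ inequivalent subsets of $B$ whose stabilizers in $\Pi_B$ have orbits of length less than $m_0^2$ on $B$. If $|B|<m_0^2$, take subsets of different sizes. Otherwise take unions of translates of $B'$, using the primitive action on the translates of $B'$ inside $B$. Now use these $c$ subsets as colours for the translates of $B$, and apply (a). ∎

**Lemma 3.3.** *A restricted group $G$ contains a tuple of bounded length with $p$-solvable centralizer.*

*Proof.* We begin with an observation. Given any family of representations $\rho_i:M\to GL_m(F_i)$, there is an $m^2$-tuple $x$ in $M$ such that every $\rho_i(C_M(x))$ is $p$-solvable. To see this, repeatedly apply Lemma 3.1(b) in the current centralizer. As long as its image under $\rho_i$ is not $p$-solvable, the linear span of that image strictly decreases.

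Let $R$ be the largest normal $p$-solvable subgroup of $G$. The socle of $G/R$ is a product $M/R=\prod_{i\in J}L_i$ of nonabelian simple groups of order divisible by $p$. Choose $J_0\subseteq J$ by Lemma 3.2(b). Choose a $p$-element of $M$ whose image in $M/R$ has support exactly $J_0$. Its centralizer $G_1$ has bounded orbits on $J$.

Apply the observation to the permutation representations of $G_1$ on these orbits. We obtain a centralizer $G_2$ that induces a $p$-solvable group on $J$. By (C1), $G_2/(G_2\cap M)$ is $p$-solvable.

Finally apply the observation to the projections $G_2\cap M\to L_i$. The $L_i$ have faithful representations of bounded degree by (C1). ∎

Let $\mathcal X_m$ be the class of subgroups of direct products of groups of order at most $m$. The next proof uses counting arguments that are standard in work on base sizes, such as [GM].

**Lemma 3.4.** *Let $X$ be $p$-solvable, and let $V$ be a faithful completely reducible $\mathbb F_pX$-module. For some $v\in V$, the group $C_X(v)$ has a normal series with four factors which are, from the bottom: abelian, in $\mathcal X_m$, abelian, and in $\mathcal X_m$. Here $m$ is bounded.*

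*Proof.* The conclusion passes to subgroups of direct products, so we may assume that $V$ is irreducible.

Suppose first that $V$ is primitive. Let $A$ be maximal among the abelian normal subgroups of $X$. By Clifford's theorem, $A$ is cyclic and spans a field $\mathbb F_q$. Put $n=\dim_{\mathbb F_q}V$ and $X_0=C_X(A)$. Then $X/X_0$ embeds in $\mathrm{Aut}(\mathbb F_q)$.

Every characteristic abelian subgroup of the Fitting subgroup $F=F(X_0)$ lies in $A$. So $F$ has class at most $2$ and centre $A$. An absolutely irreducible constituent of $V$ for $F^*=F^*(X_0)$ is faithful. Its degree is
$$|F:A|^{1/2}\prod_i n_i\le n,$$
where the $n_i\ge 2$ are degrees of irreducible representations of the components.

The simple quotients $L_i$ of the components are restricted $p'$-groups. By (C1) and the Landazuri–Seitz bounds for cross characteristic degrees [LS], we have $|L_i|\le n_i^{C}$ for a bounded $C\ge2$. Thus $|F^*/A|\le n^C$.

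The group $X_0/A$ acts faithfully on $F^*$. The kernel of its action on $F^*/A$ embeds in $\mathrm{Hom}(F^*/A,A)$. Since $F^*/A$ has at most $C\log_2 n$ generators, we get $|X_0/A|\le2^t$, where $t=2+O((\log n)^2)$ and $t\geq 2$. In particular $|X|\le q^{t+2}$.

We now bound fixed spaces. Nontrivial elements of $A$ fix only $0$. Elements outside $X_0$ are not $\mathbb F_q$-linear, so they fix at most $q^{n/2}$ vectors.

Let $g\in X_0\setminus A$. The normal subgroup $B=\langle g^X\rangle A$ is nonabelian, and is generated by $A$ and at most $t$ conjugates of $g$. These conjugates generate a group containing $[B,B]$, which has no nonzero fixed vector. Hence $g$ fixes at most $q^{n-n/t}$ vectors.

So at most $q^{t+2+n-n/t}$ vectors have nontrivial stabilizer. Let $c$ be the constant of Lemma 3.2(a) for $p$-solvable groups. We conclude that either $X$ has at least $c$ regular orbits on $V$, or $n$ is bounded. In the second case $X$ is cyclic-by-(bounded order)-by-cyclic.

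For general irreducible $V$, write $V=\bigoplus_{i\in J}V_i$, where $X$ permutes the summands transitively and the group $X_i$ induced on $V_i$ is primitive. If $X_i$ has $c$ regular orbits, use them as colours in Lemma 3.2(a). This gives a vector with trivial stabilizer.

Otherwise choose $v$ with support a subset of $J$ as in Lemma 3.2(b). Then $C_X(v)$ is an extension of a subgroup of $\prod X_i$ by a permutation group with bounded orbits. This gives the required series. ∎

*Proof of Theorem C.* By Lemmas 3.1(a) and 3.3 we may assume that $G$ is $p$-solvable. Tuples lift from $G/O_{p'}(G)$, so we may assume that $G$ has characteristic $p$. We find a tuple of bounded length whose centralizer is a $p$-group.

Put $X=G/O_p(G)$. Let $U$ be the Frattini quotient of $O_p(G)$, and let $V$ be the largest semisimple quotient of the $X$-module $U$.

The module $V$ is faithful. Indeed, let $D$ be the largest normal $p'$-subgroup of its kernel. Then $[U,D]$ is a direct summand of $U$ with no simple quotient centralized by $D$. So $[U,D]=0$, and $D=1$. The kernel is $p$-solvable and has no nontrivial normal $p$-subgroup either, so it is trivial.

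If $x\in O_p(G)$ lifts $v\in V$, then $C_G(x)$ has characteristic $p$ and
$$C_G(x)/C_{O_p(G)}(x)\hookrightarrow C_X(v).\tag{1}$$

Call a class $\mathcal X$ *removable* if there is a $t$ with the following property: every $p$-solvable group of characteristic $p$ that is an extension of a normal $p$-subgroup by a group in $\mathcal X$ contains a $t$-tuple whose centralizer is a $p$-group.

Suppose that $\mathcal X$ and $\mathcal Y$ are removable, and that $\mathcal Y$ is closed under subgroups. Then the class of $\mathcal X$-by-$\mathcal Y$ groups is removable: first treat the preimage of the normal $\mathcal X$-subgroup, and then the resulting centralizer. So by (1) and Lemma 3.4, it suffices to show that the class of abelian groups and each $\mathcal X_m$ are removable.

If $X$ is abelian, take $v$ with a nonzero component in each summand of a decomposition of $V$ into irreducibles. Then $C_X(v)=1$.

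For $\mathcal X_m$ we use induction on $m$. Suppose first that $X$ is a direct product of nonabelian simple groups of order at most $m$. Over its endomorphism field, each irreducible summand of $V$ is a tensor product of absolutely irreducible modules for the simple factors. Choose $v$ to be a nonzero pure tensor in each summand. Then $C_X(v)$ fixes a line in every tensor factor, so it projects to a proper subgroup of every simple factor. Thus $C_X(v)\in\mathcal X_{m-1}$, and these products form a removable class.

Finally let $Y$ be a subdirect product of nontrivial groups $Y_i$ of order at most $m$. Choose minimal normal subgroups $M_i$ of the $Y_i$. Then $Y\cap\prod M_i$ is a subdirect product of simple groups. So it is the direct product of an abelian group and of nonabelian simple groups of order at most $m$. The quotient of $Y$ by it lies in $\mathcal X_{m-1}$. Hence $\mathcal X_m$ is removable. ∎

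## 4. Groups of characteristic p

**Lemma 4.1.** *A restricted group $Y$ has a $p'$-subgroup of order at least $(|Y|_{p'})^{\varepsilon}$, where $\varepsilon>0$ and $1/\varepsilon$ is bounded.*

*Proof.* A restricted simple group $L$ has such a subgroup $U$ whose conjugacy class is $\mathrm{Aut}(L)$-invariant. This is clear if $L$ is abelian. If $L$ is nonabelian of bounded order, take a nontrivial Sylow subgroup for a prime other than $p$. Otherwise $L$ is of Lie type of bounded rank, say in characteristic $r$. Take a Sylow $r$-subgroup if $r\ne p$, and a Cartan subgroup if $r=p$.

In general let $N=L^k$ be minimal normal in $Y$. The Frattini argument gives $Y=N\,N_Y(U^k)$. By induction $Y/N$ has a $p'$-subgroup of the required order. A minimal subgroup $D$ of $N_Y(U^k)$ mapping onto it is a $p'$-group, since $D\cap N\le\Phi(D)$. Take $DU^k$. ∎

**Proposition 4.2.** *Let $G$ have characteristic $p$ and act transitively on a set $\Omega$, with $|\Omega|>1$ prime to $p$. Then there is a tuple $x$ of bounded length such that $C_G(x)$ is not transitive on the fixed set $\Omega^x$.*

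*Proof.* Write $G^\Omega$ for the induced permutation group. It has no nontrivial normal $p$-subgroup, so $O_p(G)$ acts trivially on $\Omega$. Also $|\Omega^x|\equiv|\Omega| \pmod p$ for every tuple $x$.

We may make the following replacements a bounded number of times. Each preserves the hypotheses, and a solution for the new pair gives one for the old pair.

* **(R1)** Replace $\Omega$ by a quotient $\Omega'$ with more than one point. The fibres have size prime to $p$, so $\Omega^x\to\Omega'^x$ is always onto.
* **(R2)** Replace $(G,\Omega)$ by $(G_B,B)$, where $B$ is a block with more than one point. An element carrying one point of $B$ to another lies in $G_B$.
* **(R3)** Replace $(G,\Omega)$ by $(C_G(x),\Omega^x)$, where $x$ has bounded length and $|\Omega^x|>1$. If the new action is intransitive, we are already done.
* **(R4)** Given a $p'$-subgroup $D\le G^\Omega$, replace $G$ by a subgroup whose kernel on $\Omega$ is a $p$-group and whose image meets $D$ trivially.

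To justify (R4), let $M$ be the preimage of $D$. It has characteristic $p$, so Theorem C gives a tuple $x$ in $M$ with $C_M(x)$ a $p$-group. This tuple acts trivially on $\Omega$. Apply (R3).

*Case 1: $G^\Omega$ is restricted.* By (R1) we may assume that it is primitive, so $|G^\Omega|\le|\Omega|^b$ by (C2). By Lemma 4.1, every transitive subgroup has a $p'$-subgroup of order at least $|\Omega|^\varepsilon$. So each use of (R4) divides $|G^\Omega|$ by at least $|\Omega|^\varepsilon$. Transitivity is lost after at most $\lceil b/\varepsilon\rceil$ uses.

*Case 2: $G^\Omega$ is primitive with nonabelian socle $L^k$.* Here $G^\Omega\le\mathrm{Aut}(L)\wr\mathrm{Sym}_k$. By the O'Nan–Scott theorem [LPS], one of the following holds.

1. $|\Omega|=|L|^l$ with $l\ge k/2$.
2. $\Omega=\Delta^k$ and $G^\Omega\le A\wr\mathrm{Sym}_k$ in product action, where $A\le\mathrm{Sym}(\Delta)$ is primitive and almost simple with socle $L$.

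Since $4$ divides $|L|$, in both cases $r^k$ divides $|\Omega|$ for some prime $r$. So $|\Omega|$ does not divide $k!$.

Suppose $p\nmid|L|$. Apply (R4) with $D=L^k$. The new image meets $\mathrm{Aut}(L)^k$ in a normal subgroup that is solvable of derived length at most $3$, by (C1). If this subgroup is nontrivial, the last nontrivial term of its derived series is an abelian normal subgroup of the image, and so is a $p'$-group. Apply (R4) to that term. After at most three such steps the image embeds in $\mathrm{Sym}_k$, so it cannot be transitive.

Suppose $p\mid|L|$. Then we are in the second situation. Let $Q\le L$ be a $p$-subgroup maximal subject to $|\Delta^Q|>1$. We claim that $W=N_L(Q)/Q$ is thin. This is clear if $Q$ is a Sylow subgroup. Otherwise, as $|\Delta|$ is prime to $p$, every point of $\Delta^Q$ is fixed by a nontrivial $p$-subgroup of $W$. Each such subgroup fixes only one point of $\Delta^Q$. So a point stabilizer in $W$ is strongly $p$-embedded.

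Proposition 2.2 now gives a $p$-element $y\in L$ with $|\Delta^y|>1$ and $C_L(y)$ restricted. Choose a $p$-element $z\in L$ that is trivial if and only if $y$ is nontrivial. Lift $(y,z,\dots,z)$ to a $p$-element $x\in G$.

The group $C_G(x)$ preserves the first coordinate. So $\Delta^y$ is a quotient of the $C_G(x)$-set $\Omega^x$. The group induced on $\Delta^y$ is a section of the restricted group $C_A(y)$. Thus (R3) and (R1) reduce us to Case 1.

*General case.* By (R4) with $D=1$, we may assume that $G^\Omega=G/O_p(G)$. Let $R$ be a minimal normal subgroup of $G^\Omega$, and let $B$ be an orbit of $R$. Then $B$ is a block with more than one point. If $R$ is nonabelian, a primitive quotient of $(G_B,B)$ has nonabelian socle, and Case 2 applies.

So let $R$ be an elementary abelian $r$-group, with $r\ne p$. Let $R_0$ be its kernel on $B$. The group $R$ acts faithfully on the Frattini quotient $V$ of $O_p(G)$. Let $V_1,\dots,V_s$ be the homogeneous components of $V$ for $R$. Their kernels $R_1,\dots,R_s$ have index at most $r$ and trivial intersection.

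Put $R_J=\bigcap_{i\in J}R_i$, and choose $J$ minimal subject to $R_0R_J\ne R$. By minimality, $|R:R_0R_J|=r$. Let $x\in O_p(G)$ lift a vector whose nonzero components are exactly those indexed by $J$.

Then $x$ acts trivially on $B$. Its centralizer in $G_B$ permutes the $V_i$ with $i\in J$, so it normalizes $R_0R_J$. It therefore permutes the $r$ orbits of $R_0R_J$ on $B$, and normalizes the regular cyclic group $R/R_0R_J$ acting on them. The induced group lies in $AGL_1(r)$, which is solvable. So (R2), (R3) and (R1) reduce us to Case 1. ∎

## 5. Proofs of Theorems A and B

We use the standard theory of fusion systems from [AKO, Part I]. Until the proof of Theorem A, let $\mathcal F=\mathcal F_S(G)$, and let $\mathcal E\subseteq\mathcal F$ be a saturated subsystem on the same group $S$.

Call $Q\le S$ *controlled* if $\mathrm{Hom}_{\mathcal E}(Q,S)=\mathrm{Hom}_{\mathcal F}(Q,S)$. This property is invariant under $\mathcal F$-conjugacy.

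Suppose $\mathcal E\ne\mathcal F$. By Alperin's fusion theorem, we can choose a non-controlled subgroup $P$ of maximal order so that $P$ is $S$ or is $\mathcal F$-essential, and $\mathrm{Aut}_{\mathcal E}(P)\ne\mathrm{Aut}_{\mathcal F}(P)$. In either case $O_p(\mathrm{Out}_{\mathcal F}(P))=1$. By [BGH, Main Lemma 2.4 and Step 2 of its proof]:

* **(B1)** If $Q\trianglelefteq P$ is controlled, then $\mathrm{Aut}_{\mathcal F}(P)=\langle\mathrm{Aut}_{\mathcal E}(P),\,C_{\mathrm{Aut}_{\mathcal F}(P)}(Q)\rangle$.
* **(B2)** If $P<S$, then $\mathrm{Out}_{\mathcal E}(P)$ is strongly $p$-embedded in $\mathrm{Out}_{\mathcal F}(P)$.

**Lemma 5.1.** *Let $K\trianglelefteq G$ and $T=S\cap K$.*

*(a) If $\mathcal E\ne\mathcal F$, then $T$ or some essential subgroup of $\mathcal F_T(K)$ is contained in a non-controlled subgroup.*

*(b) If $G=KS$ and $\mathcal F_T(K)\subseteq\mathcal E$, then $\mathcal E=\mathcal F$.*

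*Proof.* Suppose $\mathcal E\ne\mathcal F$, and take $P$ as above. Put $Q=P\cap K$ and $C=C_{\mathrm{Aut}_{\mathcal F}(P)}(Q)$. Both $C$ and $\mathrm{Aut}_K(P)$ are normal in $\mathrm{Aut}_{\mathcal F}(P)$. Their intersection centralizes $Q$ and $P/Q$. So it is a normal $p$-subgroup, and lies in $\mathrm{Inn}(P)$.

We claim that if $Q$ is controlled, then $T\le P$. Suppose not. Then $N_T(P)\not\le P$, and since $P$ is centric, $\mathrm{Out}_T(P)$ is a nontrivial $p$-subgroup of $\mathrm{Out}_{\mathcal E}(P)$. The image of $C$ centralizes it. By (B2) we get $C\le\mathrm{Aut}_{\mathcal E}(P)$, contradicting (B1).

(a) If $T\le P$, we are done. Otherwise $Q$ is not controlled. Since $G=N_G(T)K$, Alperin's theorem for $K$ expresses every $\mathcal F$-morphism on $Q$ as a composite of restrictions of $\mathcal F$-automorphisms of $T$ and of essential subgroups of $\mathcal F_T(K)$. So one of these groups is not controlled.

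(b) Here every subgroup of $T$ is controlled, and in particular $Q$ is. The quotient $\mathrm{Aut}_{\mathcal F}(P)/\mathrm{Aut}_K(P)$ is a $p$-group. So $C$ is a normal $p$-subgroup and lies in $\mathrm{Inn}(P)$, contradicting (B1). ∎

The next lemma shows that a failure of control persists in centralizers.

**Lemma 5.2.** *Let $Q$ be fully $\mathcal F$-centralized and controlled, with $C_{\mathcal E}(Q)=C_{\mathcal F}(Q)$. Then every subgroup of $S$ containing an $\mathcal F$-conjugate of $Q$ is controlled.*

*Proof.* Call a subgroup $Q$ *good* if $Q'U$ is controlled for every $\mathcal F$-conjugate $Q'$ of $Q$ and every $U\le C_S(Q')$.

For fully centralized $Q$, being good is equivalent to the hypothesis of the lemma. One direction is clear. For the other, take an $\mathcal F$-morphism $\alpha$ defined on $Q'U$. Since $Q$ is controlled, the extension axiom in $\mathcal E$ lets us move $Q'$ and $\alpha(Q')$ to $Q$, together with their centralizers, in such a way that $\alpha$ becomes the identity on $Q$. It then lies in $C_{\mathcal F}(Q)=C_{\mathcal E}(Q)$.

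Now let $Q$ be good. We claim that every $R$ with $Q\le R\le N_S(Q)$ is controlled. Let $\alpha\in\mathrm{Hom}_{\mathcal F}(R,S)$. The $\mathcal E$-class and the $\mathcal F$-class of $Q$ agree. So, composing with $\mathcal E$-morphisms defined on normalizers, we may assume that $Q$ is fully normalized and that $\alpha(Q)=Q$. The restriction $\alpha|_Q$ lies in $\mathcal E$, and it extends to $R$ in $\mathcal E$ by the extension axiom. We may therefore assume that $\alpha|_Q=\mathrm{id}$.

Then $\alpha$ belongs to the fusion system $\mathcal F_1$ of the group $N_S(Q)C_G(Q)$ on its Sylow subgroup $N_S(Q)$. Let $\mathcal E_1=N_{\mathcal E}^{\mathrm{Aut}_S(Q)}(Q)$. This is a saturated subsystem of $\mathcal F_1$ on $N_S(Q)$ [AKO, I.5.5]. It contains $C_{\mathcal E}(Q)$, which is the fusion system of $C_G(Q)$. Lemma 5.1(b) gives $\mathcal E_1=\mathcal F_1$, proving the claim.

The claim also applies to all conjugates of $Q$. It follows that if $Q\trianglelefteq R$, then $R$ is good. Subgroups of $p$-groups are subnormal, so every overgroup of a good subgroup is good, and hence controlled. ∎

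**Proposition 5.3.** *There is a bounded $n$ such that, if every abelian subgroup of $S$ of rank at most $n$ is controlled, then $\mathcal E=\mathcal F$.*

*Proof.* Call $(G,\mathcal E)$ an *$n$-counterexample* if the hypothesis holds for $n$ but $\mathcal E\neq\mathcal F$. We take such a pair with $n$ large and derive a contradiction.

*Step 1: passing to a centralizer.* Suppose $K=L_{p'}(G)\neq1$. Write $K/O_{p',p}(K)=\prod L_i$, where the $L_i$ are nonabelian simple of order divisible by $p$. Let $Q\le S\cap K$ be a subgroup supplied by Lemma 5.1(a). Then $Q$ is centric in the fusion system of $K$, and $N_K(Q)/Q$ is thin.

The same holds in $K/O_{p'}(K)$. This group is a central extension of $\prod L_i$ by a $p$-group contained in the image of $Q$. So the image of $Q$ in $\prod L_i$ is radical, and hence is the product of its projections $Q_i$. Each $N_{L_i}(Q_i)/Q_i$ is thin, and each $Q_i$ is nontrivial because $Q$ is centric.

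By Proposition 2.2 there is $x\in Q$ whose image in each $L_i$ is nontrivial and has restricted centralizer. (If the proposition supplies the identity, then $L_i$ is restricted and any nontrivial element of $Q_i$ will do.) Consequently $C_K(x)$ is restricted. Also $[K,x]=K$, because $[K,x]$ covers $K/O_{p'}(K)$ and $K$ is generated by $p$-elements.

Conjugate $x$ so that $\langle x\rangle$ is fully centralized. It is controlled, and one of its conjugates lies in a non-controlled subgroup. By Lemma 5.2, $C_{\mathcal E}(x)\ne C_{\mathcal F}(x)$. Hence $(C_G(x),C_{\mathcal E}(x))$ is an $(n-1)$-counterexample.

*Step 2: the process stops after boundedly many steps.* Iterating Step 1 gives $G_0=G$ and $G_i=C_{G_{i-1}}(x_i)$. Put $K_i=L_{p'}(G_i)$. By (C4) we have $K_{i+1}\le C_{K_i}(x_{i+1})$. In particular $K_1$ is restricted.

Suppose $K_t\ne1$ with $t\ge1$. Then $K_t$ is not $p$-solvable. So it has nontrivial image under some projection $\rho:K_1\to L$ onto a simple factor of $K_1/O_{p',p}(K_1)$. By (C1), $L\le GL_m(F)$ with $m$ bounded.

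For $1\le i<t$, the element $\rho(x_{i+1})$ centralizes $\rho(K_{i+1})$. It does not centralize $\rho(K_i)$, since $[K_i,x_{i+1}]=K_i$. So the linear spans of the $\rho(K_i)$ strictly decrease, and $t\le m^2$.

Thus after boundedly many steps we have $L_{p'}(G)=1$. Factoring out $O_{p'}(G)$ does not change the fusion systems. So, at a bounded cost in $n$, we may assume that $G$ has characteristic $p$.

*Step 3: characteristic $p$.* Put $U=O_p(G)$ and
$$H=\{g\in G: c_g|_U\in\mathrm{Aut}_{\mathcal E}(U)\}.$$
This is a subgroup containing $S$.

If $H=G$, then $U$ is controlled. As $C_G(U)=Z(U)$, Lemma 5.2 shows that all overgroups of $U$ are controlled. Every morphism in $\mathcal F$ extends to such an overgroup, so $\mathcal E=\mathcal F$, a contradiction. Hence $H<G$.

Let $P$ be $\mathcal E$-essential. Then $\mathrm{Aut}_U(P)$ is a normal $p$-subgroup of $\mathrm{Aut}_{\mathcal E}(P)$, so $N_U(P)\le P$, and therefore $U\le P$. Alperin's theorem now gives $\mathcal E\subseteq\mathcal F_S(H)$.

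So $n$-tuples in $H$ that are conjugate in $G$ are conjugate in $H$. Equivalently, $C_G(x)$ is transitive on $(G/H)^x$ for every $n$-tuple $x$. For $n$ large this contradicts Proposition 4.2. ∎

*Proof of Theorem A.* Take $n(p)$ at least $a(p)+1$ and at least the bound in Proposition 5.3. Padding tuples with identity elements shows that the map on $\mathrm{Rep}(\mathbb Z_p^k,-)$ is bijective for all $k\le n$. In particular $\varphi$ is injective. So we may regard $\mathcal E$ as a subsystem of $\mathcal F=\mathcal F_S(G)$ on $T\le S$. By Proposition 5.3 it suffices to prove $T=S$.

By Theorem C and surjectivity, there is an $a(p)$-tuple $x$ in $T$ with $C_G(x)$ $p$-nilpotent. Choose it with $\langle x\rangle$ fully $\mathcal E$-centralized, and put $Q=C_T(x)$. Injectivity and the extension axiom give:

> $(**)$ If a tuple $x'$ in $T$ is $G$-conjugate to $x$, then some $\mathcal E$-morphism $C_T(x')\to Q$ takes $x'$ to $x$.

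Let $Q^*\ge Q$ be a Sylow $p$-subgroup of $C_G(x)$, and let $y\in Q^*$. The tuple $(x,y)$ is $G$-conjugate into $T$. By $(**)$, $y$ is $C_G(x)$-conjugate into $Q$. Since $C_G(x)$ is $p$-nilpotent, $y$ is $Q^*$-conjugate into $Q$. A finite group is not the union of the conjugates of a proper subgroup, so $Q=Q^*$. As $C_G(Q)\le C_G(x)$, it follows that $Q$ is $\mathcal F$-centric.

Let $\alpha\in\mathrm{Hom}_{\mathcal F}(Q,T)$. By $(**)$, composing $\alpha$ with an $\mathcal E$-morphism gives an automorphism of $Q$ induced by $C_G(x)$. This automorphism is inner, by $p$-nilpotence. Hence $\mathrm{Hom}_{\mathcal F}(Q,T)=\mathrm{Hom}_{\mathcal E}(Q,T)$.

By [BGH, Lemma 2.7], the existence of an $\mathcal F$-centric subgroup $Q\le T$ with this property forces $T=S$. ∎

*Proof of Theorem B.* Clearly (1) implies (2). Also (2) implies (3), since $E_n$ is $K(n)$-local.

Assume (3), and let $T\le H$ and $S\le G$ be Sylow $p$-subgroups. For a $p$-group $P$, homotopy classes of maps $BP\to BG^\wedge_p$ correspond to conjugacy classes of homomorphisms $P\to G$ [Mi; BLO, §2]. So $f|_{BT}$ is induced by a homomorphism $\varphi:T\to S$. Applying the same fact to the subgroups of $T$ shows that $\varphi$ is fusion preserving.

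By [HKR, Theorem C], there is a nonzero $E_n^*[1/p]$-algebra $\Lambda$ such that $\Lambda\otimes_{E_n^*}E_n^*(BG)$ is naturally the ring of $\Lambda$-valued functions on $\mathrm{Rep}(\mathbb Z_p^n,\mathcal F_S(G))$. Restriction from $H$ to $T$ is injective on these function rings. So $\Lambda\otimes f^*$ is pullback along the map induced by $\varphi$, and that map must be bijective.

By Theorem A, $\varphi$ is an isomorphism of fusion systems. By the stable elements formula, $f$ is a mod $p$ cohomology isomorphism. Both spaces are $p$-complete, so $f$ is a homotopy equivalence. ∎

## 6. Limits of the result

The examples in [BGH] show that $n(p)\ge2$. We do not know whether $n(p)=2$ works, or whether $n(p)$ can be taken independent of $p$. The source in Theorem A may be exotic, but our proof needs the target to come from a group.

By [BGH, Theorem B], abelian subgroups of bounded *exponent* detect control of fusion. By Proposition 5.3, so do those of bounded *rank*. For odd $p$, one cannot bound both at once.

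To see this, take $H=\mathrm{Alt}_{p^k}<G=\mathrm{Sym}_{p^k}$. For $k$ large, a $p$-subgroup $A$ of bounded order has two isomorphic orbits. Interchanging them is an odd permutation centralizing $A$, so $H$ controls the fusion of $A$. But the $G$-class of a $p^k$-cycle splits in $H$, so $H$ does not control $p$-fusion.

## References

[AF] J. L. Alperin, P. Fong, *Weights for symmetric and general linear groups*, J. Algebra 131 (1990).

[AKO] M. Aschbacher, R. Kessar, B. Oliver, *Fusion Systems in Algebra and Topology*, Cambridge, 2011.

[Ba] L. Babai, *Asymmetric coloring of locally finite graphs and profinite groups: Tucker's conjecture confirmed*, J. Algebra 607 (2022).

[BCP] L. Babai, P. J. Cameron, P. P. Pálfy, *On the orders of primitive groups with restricted nonabelian composition factors*, J. Algebra 79 (1982).

[BGH] D. J. Benson, J. Grodal, E. Henke, *Group cohomology and control of p-fusion*, Invent. Math. 197 (2014), 491–507.

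[BLO] C. Broto, R. Levi, B. Oliver, *Homotopy equivalences of p-completed classifying spaces of finite groups*, Invent. Math. 151 (2003), 611–664.

[Bo] A. K. Bousfield, *On K(n)-equivalences of spaces*, Contemp. Math. 239 (1999).

[GLS2], [GLS3] D. Gorenstein, R. Lyons, R. Solomon, *The Classification of the Finite Simple Groups*, Numbers 2 and 3, AMS, 1996 and 1998.

[GM] D. Gluck, K. Magaard, *Base sizes and regular orbits for coprime affine permutation groups*, J. London Math. Soc. 58 (1998), 603–618.

[Go] D. Gorenstein, *Finite Groups*, Harper & Row, 1968.

[HKR] M. J. Hopkins, N. J. Kuhn, D. C. Ravenel, *Generalized group characters and complex oriented cohomology theories*, J. Amer. Math. Soc. 13 (2000).

[HL] E. Henke, J. Liao, *Control of fusion by abelian subgroups of the hyperfocal subgroup*, arXiv:1611.04403.

[HP] Z. Halasi, K. Podoski, *Every coprime linear group admits a base of size two*, Trans. Amer. Math. Soc. 368 (2016).

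[KL] P. Kleidman, M. Liebeck, *The Subgroup Structure of the Finite Classical Groups*, Cambridge, 1990.

[LPS] M. W. Liebeck, C. E. Praeger, J. Saxl, *On the O'Nan–Scott theorem for finite primitive permutation groups*, J. Austral. Math. Soc. A 44 (1988).

[LS] V. Landazuri, G. M. Seitz, *On the minimal degrees of projective representations of the finite Chevalley groups*, J. Algebra 32 (1974).

[Mi] G. Mislin, *On group homomorphisms inducing mod-p cohomology isomorphisms*, Comment. Math. Helv. 65 (1990).

[Sa] L. Sabatini, *On stabilizers in finite permutation groups*, arXiv:2411.18534.

[WXZ] L. Wang, X. Xu, J. Zhang, *Control of fusion by elementary abelian subgroups of rank at least 2*, arXiv:2412.11173.
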